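# Level–rank duality for integrable modules over affine $\mathfrak{gl}(m|n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kac and Wakimoto classified the integrable simple highest weight modules over $\widehat{\mathfrak{gl}}(m|n)$. At level 1 they constructed these modules from free fields and computed their characters. We prove that at every level $k<n$ the category of finitely generated integrable modules is, up to twists by the supertrace, a Kazhdan–Lusztig category of $\widehat{\mathfrak{sl}}_k$ at level $n-m-2k$. This gives a construction and a character formula for every integrable simple module of level $k<n$, including the critical level, and for those with integer labels at level $k=n$. For every $k\ge1$ we also decide whether all integrable simple modules are modules over the simple affine vertex algebra. The answer to this question of Kac and Wakimoto is negative in general.

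## 1. Results

### 1.1. Setting

Fix integers $m\ge2$, $n\ge1$, $k\ge1$. Let $\mathfrak g=\mathfrak{gl}(m|n)$, with matrix units $E_{pq}$ indexed by $1,\dots,m,\bar1,\dots,\bar n$. Let $\epsilon_i,\eta_j$ be dual to $E_{ii},E_{\bar j\bar j}$, so that $\operatorname{str}=\sum\epsilon_i-\sum\eta_j$. We consider $\hat{\mathfrak g}$-modules of level $k$ with an energy operator $D$:
$$[x(r),y(s)]=[x,y](r+s)+rk\,\delta_{r+s,0}\operatorname{str}(xy),\qquad [D,x(r)]=-r\,x(r).$$
The critical level is $k=n-m$. Put $I=\sum E_{pp}$. Parity shifts are ignored.

Let $\mathcal I$ be the category of weight modules that are integrable over $\widehat{\mathfrak{sl}}_m$ and have finite-dimensional energy spaces, with energies in a finite union of sets $e+\mathbb Z_{\ge0}$. Its simple objects are the principal integrable highest weight modules of [KW].

**Classification** ([KW, Theorem 2.1]). *The weight $\sum a_i\epsilon_i+\sum b_j\eta_j$ is the highest weight of a simple object of $\mathcal I$ if and only if the numbers $a_i-a_{i+1}$, $b_j-b_{j+1}$ and $k'=k-a_1+a_m$ lie in $\mathbb Z_{\ge0}$ and, when $k'<n$, there are integers $r,s\ge0$ with*
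$$r+s=k',\qquad a_m+b_{s+1}=s,\qquad b_{s+1}=b_{n-r}.\tag{1}$$

### 1.2. Previous results

Kac and Wakimoto treated level 1 by free fields [KW, Theorems 3.1 and 8.2]. In §9.1 they posed the character problem at higher levels, singling out the critical level. In §9.4 they asked whether every integrable module is a module over the simple vertex algebra $V_k$. The best later results known to me are these.

- For $n=1$, characters and blocks are known at all levels, by Serganova [S] and Gorelik–Serganova [GS].
- Gorelik–Kac [GK2] proved the Kac–Wakimoto character formula for non-critical integrable modules that are maximally atypical and tame. They also treated typical relatively integrable modules.
- Gorelik–Serganova [GS] answered the question of §9.4 positively. See [GK3] for admissible levels.

In the last two items, integrability refers to the largest even component, which here means $m\ge n$.

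### 1.3. New results

Assume $k\le n$. Throughout, $\nu=(\nu_1\ge\dots\ge\nu_k)\in\mathbb Z^k$, and $W_\nu$ is the corresponding simple $GL_k$-module. Write $\nu+N=(\nu_a+N)_a$, $\|\nu\|=\sum|\nu_a|$ and $t_+=\max(t,0)$. Define partitions by $\alpha_j=(\nu_j)_+$ and $\beta_j=(-\nu_{k+1-j})_+$, with transposes $\alpha',\beta'$. Set
$$\lambda_\nu=\sum_{i=1}^m\alpha'_i\,\epsilon_i+\sum_{j=1}^n\big((\alpha_j-m)_+-\beta_{n+1-j}\big)\eta_j .$$
Let $L_\nu$ be the simple $\hat{\mathfrak g}$-module with highest weight $\lambda_\nu$ and lowest energy $\|\nu\|/2$.

Write $X\langle e\rangle$ for $X$ with energies raised by $e\in\mathbb C$. Write $X^c$ for the *twist* of $X$ by $x(r)\mapsto x(r)+c\,\delta_{r,0}\operatorname{str}x$. By Lemma 1 below, the $L_\nu^c\langle e\rangle$ exhaust the simple objects of $\mathcal I$ if $k<n$. If $k=n$, they exhaust those with integer labels, that is, with $a_m+b_1\in\mathbb Z$. Let $\mathcal I_0\subset\mathcal I$ consist of the modules whose composition factors all have the form $L_\nu\langle e\rangle$.

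Put $\mathfrak s=\mathfrak{sl}_k$ and
$$\ell=n-m-2k .$$
Let $\mathcal K$ be the category of graded $\hat{\mathfrak s}$-modules of level $\ell$, with the same finiteness conditions on the grading, equipped with a compatible rational $GL_k$-action extending that of $\mathfrak s$. Let $V(\nu)\in\mathcal K$ be the Weyl module induced from $W_\nu^*$ in degree 0, and $S(\nu)$ its simple quotient.

Let $F$ be the $k$-th tensor power of the level 1 Fock space of [KW]. For $M\in\mathcal K$, let $\Phi(M)$ be the relative BRST cohomology of $\hat{\mathfrak s}$ with coefficients in $F\otimes M$ (see §3).

**Theorem A.** *Let $k\le n$.*

1. *$\Phi(M)$ is concentrated in degree 0. The functor $\Phi:\mathcal K\to\mathcal I_0$ is exact and fully faithful. It gives a bijection between the submodules of $M$ and those of $\Phi(M)$.*
2. *$\Phi(S(\nu))\cong L_\nu$. If $k<n$, then $\Phi(V(\nu))$ is the maximal quotient in $\mathcal I$ of the Verma module covering $L_\nu$.*
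3. *$\Phi$ is an equivalence between the finitely generated objects of $\mathcal K$ and those of $\mathcal I_0$. If $k<n$, every finitely generated object of $\mathcal I$ is a direct sum of twists of objects of $\mathcal I_0$.*

Let $q$ record the energy, and put $\varphi(q)=\prod_{r\ge1}(1-q^r)$. The level 1 characters $f_s$ of [KW] are given by
$$f(z)=\sum_s f_sz^s=\prod_{r\ge1}\frac{\prod_i(1+ze^{\epsilon_i}q^{r-1/2})(1+z^{-1}e^{-\epsilon_i}q^{r-1/2})}{\prod_j(1-ze^{\eta_j}q^{r-1/2})(1-z^{-1}e^{-\eta_j}q^{r-1/2})}.$$
Define
$$\chi_\nu=\sum_{\gamma\in\mathbb Z^k,\ \sum\gamma_b=0}q^{\frac k2\sum\gamma_b^2-\sum b\gamma_b}\,\det\big(f_{\nu_a-a+b-k\gamma_b}\big)_{a,b=1}^k .$$

**Theorem B.** *Let $k\le n$, and write $\operatorname{ch}S(\nu)=\sum_\mu p_{\nu\mu}(q)\operatorname{ch}V(\mu)$. Then*
$$\operatorname{ch}L_\nu=\sum_\mu p_{\nu\mu}(q)\,\chi_\mu .$$
*At the critical level $k=n-m$ this becomes*
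$$\operatorname{ch}L_\nu=\frac{\varphi(q)^{k-1}\,\chi_\nu}{\prod_{a<b}(1-q^{\nu_a-\nu_b+b-a})}.$$

If $k\ne n-m$, then $\ell$ is non-critical, and Kashiwara–Tanisaki [KT] give the $p_{\nu\mu}$ in terms of (inverse) Kazhdan–Lusztig polynomials of the affine symmetric group. No tameness or atypicality condition is imposed.

Write $V^k(\cdot)$ for a universal affine vertex algebra and $V_k(\cdot)$ for its simple graded quotient.

**Theorem C.**

1. *Let $k\le n$. Then $L_\nu^c$ is a $V_k(\mathfrak g)$-module if and only if $S(\nu)$ is a $V_\ell(\mathfrak{sl}_k)$-module.*
2. *For arbitrary $k\ge1$ the following are equivalent:*
   - *(i) every simple object of $\mathcal I$ is a $V_k(\mathfrak g)$-module;*
   - *(ii) $E_{1m}(-1)^{k+1}\mathbf 1$ generates the maximal graded submodule of $V^k(\mathfrak g)$;*
   - *(iii) $k=1$ or $n-m-k\notin\{0,2,3,4,\dots\}$.*

For $m\ne n$ a Heisenberg factor splits off, so Theorem C also holds for $\mathfrak{sl}(m|n)$. If $\ell\ge0$, the condition in part 1 is $\nu_1-\nu_k\le\ell$, by [FZ]. For example, the principal integrable $\widehat{\mathfrak{sl}}(2|6)$-module $L(\Lambda_0+\Lambda_1)$ is not a $V_2$-module. Part 2 is new for $m<n$, $k\ge2$. Characters at levels $k>n$ are not treated here.

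The dual pair acting on $F$ is the super version of I. Frenkel's [F]. Related cosets and BRST reductions appear in [LS, FS]. Our method is to twist repeatedly by spectral flow until the problem can be solved asymptotically. The limit in §4 is modelled on the generalized Wakimoto modules of Feigin and Frenkel, and §5 uses standard highest weight category arguments.

In §§2–5 we assume $k\le n$.

## 2. Odd reflections and spectral flow

A *shuffle* $\mathfrak b$ of the lists $\epsilon_1,\dots,\epsilon_m$ and $\eta_1,\dots,\eta_n$ defines a Borel subalgebra of $\mathfrak g$. The standard shuffle has the $\epsilon$'s first, and $\mathrm{op}$ has the $\eta$'s first. A weight vector is *$\mathfrak b$-singular* if it is killed by the positive root vectors of $\mathfrak b$ and by all $x(r)$ with $r>0$.

Recall the odd reflection rule [KW, Lemma 1.4]. Reflection in an odd simple root $\gamma$ changes the highest weight $\lambda$ of a simple module to $\lambda-\gamma$ if $(\lambda,\gamma)\ne0$, and fixes it otherwise.

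Let $p_i$ be the number of $\eta$'s before $\epsilon_i$, and $q_j$ the number of $\epsilon$'s before $\eta_j$. Put
$$\lambda^{\mathfrak b}_\nu=\sum_i\big[(\alpha'_i-p_i)_+-(\beta'_{m+1-i}-n+p_i)_+\big]\epsilon_i+\sum_j\big[(\alpha_j-q_j)_+-(\beta_{n+1-j}-m+q_j)_+\big]\eta_j .$$
For the standard shuffle this is $\lambda_\nu$.

**Lemma 1.** *Parts (a) and (b) below also hold for $m=1$.*

*(a) The simple $\mathfrak g$-module with standard highest weight $\lambda_\nu+c\operatorname{str}$ has $\mathfrak b$-highest weight $\lambda^{\mathfrak b}_\nu+c\operatorname{str}$.*

*(b) The map $(\nu,c)\mapsto\lambda^{\mathfrak b}_\nu+c\operatorname{str}$ is injective.*

*(c) Every simple object of $\mathcal I$, assumed to have integer labels if $k=n$, is some $L_\nu^c\langle e\rangle$.*

*(d) Let $\gamma$ be an odd simple root of $\mathfrak b$ with $(\lambda_\nu^{\mathfrak b},\gamma)=0$. If $\lambda^{\mathfrak b}_\nu\pm\gamma=\lambda^{\mathfrak b}_\mu+c\operatorname{str}$, then $c\neq0$ and $k=n$.*

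*Proof.* (a) Suppose $\epsilon_i$ immediately precedes $\eta_j$, and put $\gamma=\epsilon_i-\eta_j$. Swapping them changes $(p_i,q_j)$ from $(j-1,i)$ to $(j,i-1)$. The pairing of a weight with $\gamma$ is the sum of its $\epsilon_i$- and $\eta_j$-coordinates.

If $\alpha_j\ge i$, the $\alpha$-terms in these two coordinates have positive sum and change by $-\gamma$. Otherwise they vanish before and after the swap. Likewise, if $\beta_{n+1-j}\ge m+1-i$, the $\beta$-terms have negative sum and change by $-\gamma$; otherwise they vanish. The two inequalities cannot both hold, because $\alpha$ and $\beta$ have at most $k\le n$ nonzero parts in total. So the formula obeys the odd reflection rule.

(b) By (a) we may take the standard shuffle. The coordinates of $\lambda_\nu$ satisfy $b_j\ge0$ for $j\le a_m$ and $b_j\le0$ for $j>a_m$. Hence $a_m=\#\{j:a_m+b_j\ge j\}$. The right side is unchanged by adding $c\operatorname{str}$, so $c$ is determined. The weight $\lambda_\nu$ then determines $\alpha$ and $\beta$.

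(c) If $k'<n$, twist so that $b_{s+1}=0$ in (1). Then $a_m=s$ and $a_1=k-r$. Otherwise $k'=k=n$, so the $a_i$ are equal, and we twist so that $a_m=\#\{j:a_m+b_j\ge j\}$.

In both cases the coordinates are integers, $k\ge a_1\ge a_m\ge0$, $b_j\ge0$ for $j\le n-k+a_1$, and $b_j\le0$ for $j>a_m$. The weight is then $\lambda_\nu$, where $\nu_j$ equals $m+b_j$ for $j\le a_m$, equals $\#\{i:a_i\ge j\}$ for $a_m<j\le a_1$, and equals $b_{n-k+j}$ for $j>a_1$.

(d) Let $\gamma=\pm(\epsilon_i-\eta_j)$. Both $\lambda^{\mathfrak b}_\nu$ and $\lambda^{\mathfrak b}_\mu$ are orthogonal to $\gamma$. By the proof of (a), both satisfy $\alpha_j<i$ and $\beta_{n+1-j}<m+1-i$, and both have zero coordinates at $\epsilon_i,\eta_j$. Thus $c=\pm1$.

Delete these two letters to get a shuffle $\bar{\mathfrak b}$ for $\mathfrak{gl}(m-1|n-1)$. The $\alpha$-terms of earlier letters do not change. Those of later letters vanish before and after the deletion, since $\alpha_j<i$. The $\beta$-terms behave symmetrically. Hence $\lambda_\nu^{\bar{\mathfrak b}}=\lambda_\mu^{\bar{\mathfrak b}}+c\operatorname{str}$. If $k\le n-1$, this contradicts (b). ∎

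**Spectral flow.** Let $\omega=\sum_{i\le m}E_{ii}$. For a module $X$, let $\sigma X$ be the same space with the new action
$$x(r)\mapsto x(r+t)+k\,\delta_{r,0}\operatorname{str}(\omega x)\quad\text{if }[\omega,x]=tx,\qquad D\mapsto D+\omega(0)+\tfrac{km}2 .$$
The standard-singular vectors of $\sigma X$ are the op-singular vectors of $X$. The definitions give
$$\lambda^{\rm op}_\nu+k\textstyle\sum_i\epsilon_i=\lambda_{\nu+m},\qquad \tfrac12\|\nu\|+\lambda_\nu^{\rm op}(\omega)+\tfrac{km}2=\tfrac12\|\nu+m\|.\tag{2}$$
So Lemma 1(a) yields
$$\sigma\big(L^c_\nu\langle e\rangle\big)\cong L^c_{\nu+m}\langle e+cm\rangle.\tag{3}$$

Put $\mathcal C=\mathcal I$ if $k<n$, and $\mathcal C=\mathcal I_0$ if $k=n$. Let $\Delta^{\mathfrak b}_\nu$ be the maximal quotient in $\mathcal C$ of the $\mathfrak b$-Verma module with highest weight $\lambda=\lambda^{\mathfrak b}_\nu$ and lowest energy $\|\nu\|/2$.

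To construct it, impose the usual relations $f_\theta^{\langle\lambda,\theta^\vee\rangle+1}v=0$ for the simple roots $\theta$ of $\widehat{\mathfrak{sl}}_m$ and $\mathfrak{sl}_n$. If $k=n$, also divide by the intersection of all submodules with quotient in $\mathcal I_0$. In bounded energy this is a finite intersection, so the quotient lies in $\mathcal I_0$. On $\mathcal C$, the module $\Delta_\nu^{\mathfrak b}$ represents the $\mathfrak b$-singular vectors of this weight and energy.

**Lemma 2.** *The module $\Delta_\nu=\Delta_\nu^{\mathfrak b}$ does not depend on $\mathfrak b$, and $\sigma\Delta_\nu\cong\Delta_{\nu+m}$. Its $\mathfrak b$-singular generator is killed by $f_\gamma$ for every simple root $\gamma$ of $\mathfrak b$ orthogonal to $\lambda_\nu^{\mathfrak b}$.*

*Proof.* Let $\mathfrak b'$ be the reflection of $\mathfrak b$ in an odd simple root $\gamma$. Let $X\in\mathcal C$ and $\lambda=\lambda_\nu^{\mathfrak b}$.

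If $(\lambda,\gamma)\ne0$, then $f_\gamma$ maps the $\mathfrak b$-singular vectors of weight $\lambda$ in $X$ bijectively to the $\mathfrak b'$-singular vectors of weight $\lambda-\gamma$. Its inverse is a multiple of $e_\gamma$.

If $(\lambda,\gamma)=0$ and $v$ is $\mathfrak b$-singular of weight $\lambda$, then $f_\gamma v$ is $\mathfrak b$-singular of weight $\lambda-\gamma$. It vanishes by Lemma 1(a),(c),(d), so $v$ is $\mathfrak b'$-singular. The converse is symmetric.

Thus $\Delta_\nu^{\mathfrak b}$ and $\Delta_\nu^{\mathfrak b'}$ represent the same functor. For even $\gamma$ the last assertion is $\mathfrak{sl}_2$-theory. Finally, by (2) and (3), $\sigma$ carries the construction of $\Delta_\nu^{\rm op}$ to the construction of $\Delta_{\nu+m}$ for the standard shuffle. ∎

Let $J=\{\bar1,\dots,\bar k\}$, and let $R$ be the set of all other indices. Put
$$d=D-\tfrac12I(0),\qquad Z=\sum_{p\in R}E_{pp}(0).$$
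Let $X_{e,z}$ be the subspace of *bidegree* $(e,z)$, where $d=e$ and $Z=z$.

Call $X\in\mathcal I$ *balanced* if its weights have integer coordinates and $D\ge|I(0)|/2$ on $\sigma^NX$ for every $N\in\mathbb Z$. Subquotients of balanced modules are balanced. By Lemma 2, every $\Delta_\nu$ is balanced.

**Lemma 3.** *A balanced module $X$ lies in $\mathcal I_0$. If $X\ne0$, there is $e$ such that $(\sigma^NX)_{e,0}\ne0$ for all large $N$.*

*Proof.* By Lemma 1(c), a composition factor has the form $L^c_\mu\langle e\rangle$ with $c\in\mathbb Z$. Then $\sigma^NX$ has the factor $L^c_{\mu+mN}\langle e+cmN\rangle$. On its highest weight vector, $D-|I(0)|/2=cmN+O(1)$ as $N\to\pm\infty$. Hence $c=0$.

For large $N$, the op-highest weight of this factor is $\sum_{j\le k}(\mu_j+mN)\eta_j$. The corresponding vector has bidegree $(e,0)$. ∎

## 3. The functor and its exactness

**Free fields.** Let $x_{pa}(r),y_{pa}(r)$, with $1\le a\le k$ and $r\in\mathbb Z$, be odd for unbarred $p$ and even for barred $p$. The only nonzero supercommutators are $[y_{pa}(r),x_{pa}(-r)]=1$. They act on the supercommutative polynomial algebra $F$ in the $x(-r)$, $r\ge0$, and the $y(-r)$, $r\ge1$. Put
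$$E_{pq}(r)=\sum_{a,s}:x_{pa}(s)y_{qa}(r-s):,\qquad e_{ab}(r)=\sum_{p,s}:x_{pa}(s)y_{pb}(r-s):.$$
Give $x(-r)$ and $y(-r)$ the $d$-degree $r$, and set $D=d+I(0)/2$.

By Wick's formula, as in [KW, §3], $F\in\mathcal I$. The $e_{ab}$ give an action of $\hat{\mathfrak s}$ of level $m-n$ and an action of $GL_k$, both commuting with $\hat{\mathfrak g}$. We use three further properties.

- $D\ge|I(0)|/2$ on $F$.
- The anti-involution $x_{pa}(r)\leftrightarrow y_{pa}(-r)$ defines a nondegenerate form on $F$. So $F\cong F^\vee$ for both actions. Here $\vee$ is the graded dual defined by $E_{pq}(r)\mapsto E_{qp}(-r)$ and $e_{ab}(r)\mapsto e_{ba}(-r)$.
- There is an invertible operator $U$ with $U1=\prod_{i\le m,\,a}x_{ia}(0)$ that commutes with the even fields and conjugates $x_{ia}(r),y_{ia}(r)$ to $x_{ia}(r-1),y_{ia}(r+1)$. It is an isomorphism $\sigma F\to F$. It commutes with $\hat{\mathfrak s}$ and multiplies $GL_k$-types by $\det^m$.

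**The BRST complex.** Let $\mathfrak s_\pm=t^{\pm1}\mathfrak s[t^{\pm1}]$. For $M\in\mathcal K$, the module $F\otimes M$ has level $-2k$. So the relative BRST complex
$$C(M)=\big(F\otimes M\otimes\Lambda(\mathfrak s_+^*)\otimes\Lambda(\mathfrak s_-)\big)^{GL_k}$$
is defined [FGZ], with the graded dual $\mathfrak s_+^*$ in degree $1$ and $\mathfrak s_-$ in degree $-1$. We add the gradings of $M$ and of the ghosts to $d$ and $D$. Then $C(M)$ is a complex in $\mathcal I$, and $\Phi(M)$ is its cohomology. The operator $U$ gives $\sigma C(M)\cong C(M\otimes\det^{-m})$.

We use two standard facts from [FGZ].

- **Poincaré duality:** $H^i(C(M^\vee))\cong H^{-i}(C(M))^\vee$.
- $C(M)$ has a filtration, finite in each energy, whose spectral sequence has first page $(H_\bullet(\mathfrak s_-,F\otimes M)\otimes\Lambda\mathfrak s_+^*)^{GL_k}$.

By the second fact, $H^{<0}(C(M))=0$ if $F\otimes M$ is free over $U(\mathfrak s_-)$. It also shows that $C(V(\nu))$ is quasi-isomorphic to its subcomplex
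$$K_\nu=(F\otimes W_\nu^*\otimes\Lambda\mathfrak s_+^*)^{GL_k}.$$
This is the $W_\nu$-multiplicity space of the Chevalley–Eilenberg complex of $\mathfrak s_+$ with coefficients in $F$. Since $\sigma K_\nu\cong K_{\nu+m}$, its terms are balanced.

Let $F_R\subset F$ be generated by the variables with $p\in R$. Define numbers $h_\nu(e,z)$ by
$$\sum h_\nu(e,z)q^eu^z=\frac{\dim W_\nu}{\varphi(q)^{k^2+1}}\sum\dim(F_R)_{e,z}\,q^eu^z.$$

**Proposition 4.** *$H^i(K_\nu)=0$ for $i>0$. For fixed $\nu,e,z$ and large $N$, we have $\dim H^0(K_{\nu+N})_{e,z}=h_\nu(e,z)$.*

*Proof.* Let $\mathbf x=(x_{\bar ja}(0))_{j,a\le k}$ and $F^{\rm loc}=F[1/\det\mathbf x]$. All our operators are differential operators, so they extend to $F^{\rm loc}$. Define $K_\nu^{\rm loc}$ with $F^{\rm loc}$ in place of $F$.

In a fixed bidegree, $K_{\nu+N}$ has the form $(\mathbb C[\mathbf x]\otimes Y\otimes\det^{-N})^{GL_k}$, with $Y$ finite-dimensional and independent of $N$. The Cauchy and Peter–Weyl decompositions give
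$$(K_{\nu+N})_{e,z}=(K^{\rm loc}_{\nu+N})_{e,z}\qquad\text{for large }N.\tag{4}$$

We claim that $H^{>0}(\mathfrak s_+,F^{\rm loc})=0$. Filter $F^{\rm loc}$ by the degree in the $y$'s. This filtration is finite in each $d$-degree. For $r>0$, the operator $e_{ab}(r)$ is a derivation preserving the $y$-degree plus a second-order term lowering it.

The derivations integrate to the group $G=\ker(SL_k[[t]]\to SL_k)$. It acts by right multiplication on the invertible matrix $\sum_{r\ge0}(x_{\bar ja}(-r))t^r$. Thus $\operatorname{gr}F^{\rm loc}$ is the tensor product of $\mathcal O(GL_k[[t]])$ and a rational $G$-module.

As a $G$-scheme, $GL_k[[t]]\cong GL_k\times(1+t\mathbb C[[t]])\times G$. By the tensor identity, $\operatorname{gr}F^{\rm loc}$ is a direct sum of copies of $\mathcal O(G)$. The Chevalley–Eilenberg complex of $\mathcal O(G)$ is the de Rham complex of an affine space. This proves the claim.

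By (4), each fixed bidegree of $\sigma^NH^i(K_\nu)\cong H^i(K_{\nu+mN})$ vanishes for $i>0$ and large $N$. Lemma 3 gives $H^i(K_\nu)=0$.

The required dimension is now an Euler characteristic. We compute it from (4) and $\dim(\mathcal O(GL_k)\otimes Y)^{GL_k}=\dim Y$. The variables with $p\in J$ and $r\ge1$ contribute $\varphi^{-2k^2}$, and the ghosts contribute $\varphi^{k^2-1}$. ∎

In particular $H^1(\mathfrak s_+,F)=0$. By self-duality $H_1(\mathfrak s_-,F)=0$, so the graded module $F$ is free over $U(\mathfrak s_-)$. Hence so is every $F\otimes M$, and $H^{<0}(C(M))=0$. Poincaré duality then gives $H^{>0}(C(M))=0$.

Therefore **$\Phi$ is exact, commutes with $\vee$, and satisfies $\Phi(V(\nu))=H^0(K_\nu)$.**

## 4. The image of a Weyl module

**Proposition 5.** $\Phi(V(\nu))\cong\Delta_\nu$.

*Proof.* Write $B_\nu=H^0(K_\nu)$, which is balanced. Put $T_\nu=(\mathbb C[\mathbf x,1/\det\mathbf x]\otimes W_\nu^*)^{GL_k}$, so that $T_{\nu+N}=(\det\mathbf x)^NT_\nu$.

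If $\nu_k\ge0$, then $(B_\nu)_{0,0}=T_\nu$ is the simple $\mathfrak{gl}(J)$-module with highest weight $\sum\nu_j\eta_j=\lambda^{\rm op}_\nu$. Its highest weight vector is op-singular. So there is a nonzero map $\pi_\nu:\Delta_\nu\to B_\nu$, unique up to a scalar, and its image contains $T_\nu$. Applying powers of $\sigma$ gives $\pi_\nu$ for all $\nu$, with $\sigma\pi_\nu=\pi_{\nu+m}$ up to a scalar.

Fix $\nu,e,z$. We prove that for large $N$
$$\dim(\Delta_{\nu+N})_{e,z}\le h_\nu(e,z)\le\dim(\operatorname{im}\pi_{\nu+N})_{e,z}.\tag{5}$$
By Proposition 4, $\pi_{\nu+N}$ is then bijective in bidegree $(e,z)$. The kernel and cokernel of $\pi_\nu$ are balanced, so they vanish by Lemma 3.

*The second inequality in (5).* Consider three families of operators, where $j,j'\le k$ and $p\in R$:

1. $E_{\bar j'\bar j}(-r)+\delta_{jj'}E_{11}(-r)$, for $r\ge1$;
2. $E_{p\bar j}(-r)$, for $r\ge0$;
3. $E_{\bar jp}(-r)$, for $r\ge1$.

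For any index $p$ and any $r\geq 0$,
$$(\det\mathbf x)^{-N}E_{p\bar j}(-r)(\det\mathbf x)^N=E_{p\bar j}(-r)+Nw_{pj}(r),\qquad w_{pj}(r)=\sum_ax_{pa}(-r)(\mathbf x^{-1})_{aj}.$$
The operators $E_{11}(-r)$ and those of the third family commute with $\det\mathbf x$. On functions of the $x$'s with index in $J$ and the $y$'s with index in $R$, the third family acts by multiplication by
$$w'_{jp}(r)=\sum_a\sum_{s=0}^{r-1}x_{\bar ja}(-s)\,y_{pa}(s-r).$$
The $w$'s and $w'$'s attached to the three families are free supercommutative generators over $\mathbb C[\mathbf x,1/\det\mathbf x]$. Indeed, they arise from the original variables by an invertible triangular substitution.

Let $\mathbf a$ be an ordered monomial in the first two families and $\mathbf b$ one in the third, with odd factors not repeated. Let $f$ run over a basis of $T_\nu$. Then $(\det\mathbf x)^{-N}\mathbf a\mathbf b(\det\mathbf x)^Nf$ is a polynomial in $N$ with leading coefficient $\mathbf a(w)\mathbf b(w')f$. These leading coefficients are linearly independent. Hence, in any fixed bidegree, the vectors $\mathbf a\mathbf b(\det\mathbf x)^Nf\in\operatorname{im}\pi_{\nu+N}$ are linearly independent for large $N$.

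All three families have supertrace zero, so these vectors are killed by $I(r)$ for $r>0$. Since $[I(r),E_{11}(-s)]=kr\delta_{rs}$, applying all monomials in the $E_{11}(-s)$, $s\ge1$, preserves linear independence. The first family contributes $\varphi^{-k^2}$ to the count, the other two contribute the character of $F_R$, and the $E_{11}(-s)$ contribute $\varphi^{-1}$. This gives $h_\nu(e,z)$ vectors.

*The first inequality in (5).* Write $\mathfrak g=\mathfrak u^-\oplus\mathfrak l\oplus\mathfrak u$, where $\mathfrak l=\mathfrak{gl}(J)\oplus\mathfrak{gl}(R)$ and $\mathfrak u$ is spanned by the $E_{\bar jp}$ with $\bar j\in J$, $p\in R$.

For large $N$, the op-singular generator $v$ of $\Delta_{\nu+N}$ is killed by $\mathfrak{gl}(R)$, by Lemma 2. By integrability it is also killed by $E_{1m}(-1)^{k+1}$. Let $M_N$ be induced from the $(\mathfrak l+\mathfrak u+t\mathfrak g[t])$-module $W_{\nu+N}\boxtimes\mathbb C$. Then $\Delta_{\nu+N}$ is a quotient of
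$$Q_N=M_N/U(\hat{\mathfrak g})E_{1m}(-1)^{k+1}v.$$

Put $\tau=N^{-1/2}$, and let $\operatorname{tr}_J$ be the trace of the $J$-block. Set $\tilde x(r)=\tau x(r)$ for $x\in\mathfrak u\oplus\mathfrak u^-$, and $\tilde x(r)=x(r)-N\delta_{r,0}\operatorname{tr}_Jx$ for $x\in\mathfrak l$. In these generators the inducing module is $W_\nu\boxtimes\mathbb C$. The only brackets that change are, for $x\in\mathfrak u$ and $y\in\mathfrak u^-$,
$$[\tilde x(r),\tilde y(s)]=\delta_{r+s,0}\operatorname{tr}_J[x,y]+\tau^2\Big(\widetilde{[x,y]}(r+s)+rk\,\delta_{r+s,0}\operatorname{str}(xy)\Big).$$
By PBW, the $M_N$ are specializations of one module over $\mathbb C[\tau]$, free of finite rank in each bidegree. Let $Q$ be the corresponding quotient at $\tau=0$. Semicontinuity of rank gives $\dim(Q_N)_{e,z}\le\dim Q_{e,z}$ for large $N$.

At $\tau=0$, the operators $\tilde E_{p\bar j}(r)$ and $\tilde E_{\bar jp}(r)$ satisfy the relations of the free fields $x_{pj}(r)$ and $y_{pj}(r)$, $p\in R$. The annihilation operators act locally nilpotently. So $Q=F_R\otimes Q^0$, where $Q^0$ is their common kernel.

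For $x\in\mathfrak l$, let $x^F(r)$ be the normally ordered bilinear in these free fields that has the same commutators with them as $\tilde x(r)$. The operators $x'(r)=\tilde x(r)-x^F(r)$ supercommute with the free fields. They define an action on $Q^0$ of an affinization of $\mathfrak l$, and $v$ generates $Q^0$ under it.

The level of this action on $\mathfrak{gl}(R)$ is $k-k=0$. By invariance, the cocycle also vanishes on $\mathfrak{sl}(R)\times\mathfrak{gl}(J)$. So the modes of $\mathfrak{sl}(R)$ span an ideal.

The defining relation of $Q$ reads
$$\sum_j\binom{k+1}j\,E^F_{1m}(-1)^{k+1-j}1\otimes E'_{1m}(-1)^jv=0 .$$
The first tensor factors have distinct degrees, and
$$E_{1m}^F(-1)^k1=k!\prod_ax_{1a}(0)y_{ma}(-1)\ne0.$$
Hence $E'_{1m}(-1)v=0$.

The algebra $\mathfrak{sl}(R)$ is perfect, and $E_{1m}$ generates it as an ideal of $\mathfrak{gl}(R)$. So all modes of $\mathfrak{sl}(R)$ kill $v$, and therefore kill $Q^0$. Thus $Q^0$ is spanned by PBW monomials in the negative modes of $\mathfrak l/\mathfrak{sl}(R)$ applied to $W_\nu$. This Lie algebra has dimension $k^2+1$, so $\dim Q_{e,z}\le h_\nu(e,z)$. ∎

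## 5. Proofs of Theorems A and B

**Simple modules.** If $\nu_k\ge0$, the part of $C(S(\nu))$ with $d=0$ has no ghosts and contains $T_\nu$. So $\Phi(S(\nu))\neq0$, and by spectral flow this holds for all $\nu$.

By exactness and Proposition 5, $\Phi(S(\nu))$ is a quotient of $\Delta_\nu$. It is also self-dual, so it is $L_\nu$. This proves Theorem A(2). It follows that $\Phi$ is faithful.

For any real $t$, each object of $\mathcal K$ or $\mathcal I$ has a finite filtration whose factors are simple or *$t$-high*, meaning that all their energies have real part greater than $t$. The functor $\Phi$ sends $t$-high modules to $t$-high modules. So $\Phi$ matches composition factors and takes values in $\mathcal I_0$.

**Standard objects.** Call the modules $V(\nu)\langle e\rangle\in\mathcal K$ and $\Delta^c_\nu\langle e\rangle\in\mathcal C$ *standard*. For standard $\Delta,\Delta'$ in either category,
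$$\dim\operatorname{Hom}(\Delta,\Delta'^\vee)=\delta_{\Delta,\Delta'},\qquad\operatorname{Ext}^1(\Delta,\Delta'^\vee)=0.\tag{6}$$
The first formula holds because $\Delta'^\vee$ has a single line of singular vectors. For the second, duality lets us assume that the highest weight of $\Delta'$ is not above that of $\Delta$. In any extension, the generator of $\Delta$ then lifts to a singular vector, and universality gives a splitting.

The same lifting argument shows that $\operatorname{Ext}^1(\Delta,X)=0$ if $X$ is $t$-high and $t$ is large in terms of $\Delta$. Clearly $\operatorname{Hom}(\Delta,X)=0$ for such $X$.

**Projectives.** Let $\Omega$ be a finite union of sets $e+\mathbb Z_{\ge0}$, and let $\mathcal K_\Omega$ consist of the modules with degrees in $\Omega$. For $e\in\Omega$, take the $\mathfrak s[t]$-module $U(\mathfrak s_+)\otimes W_\nu^*$ generated in degree $e$. Divide by its part in degrees outside $\Omega$, and induce to $\hat{\mathfrak s}$.

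The resulting module $P$ represents $M\mapsto\operatorname{Hom}_{GL_k}(W_\nu^*,M_e)$, so it is projective in $\mathcal K_\Omega$. It has a finite filtration by standard objects and maps onto $V(\nu)\langle e\rangle$. We claim that for $M\in\mathcal K_\Omega$
$$\operatorname{Hom}(P,M)\xrightarrow{\ \sim\ }\operatorname{Hom}(\Phi P,\Phi M),\qquad\operatorname{Ext}^1_{\mathcal C}(\Phi P,\Phi M)=0.\tag{7}$$

The map is injective by faithfulness. If $M$ is the dual of a standard object, both sides have the same finite dimension, by (6) and Proposition 5.

If $M$ is simple, embed it in such a dual $V^\vee$. A map $\Phi P\to\Phi M$ equals $\Phi(f)$ for some $f:P\to V^\vee$. The induced map $P\to V^\vee/M$ is killed by $\Phi$, so $f$ lands in $M$.

For general $M$, take a filtration with simple factors $S_i$ and $t$-high factors, for large $t$. Then
$$\dim\operatorname{Hom}(\Phi P,\Phi M)\le\sum_i\dim\operatorname{Hom}(P,S_i)=\dim\operatorname{Hom}(P,M).$$
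This proves the first half of (7).

For the second half, such a filtration reduces us to simple $M$. Apply $\operatorname{Hom}(\Phi P,\Phi(-))$ to $0\to M\to V^\vee\to V^\vee/M\to0$. The last map of Hom spaces is onto because $P$ is projective, and $\operatorname{Ext}^1(\Phi P,\Phi V^\vee)=0$ by (6). This proves (7).

**Submodules and fullness.** Let $X\subset\Phi M$ be a submodule. The functor $\Phi$ preserves sums of submodules, so there is a largest $M'\subset M$ with $\Phi M'\subset X$. Dividing by it, assume $M'=0$.

If $X\ne0$, a singular vector gives a nonzero map $\Delta_\nu\langle e\rangle\to X$, and hence a nonzero map $\Phi P\to X$. By (7) this map is $\Phi(f)$. Then $\Phi(\operatorname{im}f)\subset X$, a contradiction. So every submodule of $\Phi M$ comes from a submodule of $M$, which is unique by exactness and faithfulness.

Apply this to the graph of a morphism $\Phi M_1\to\Phi M_2$. It equals $\Phi\Gamma$ for some $\Gamma\subset M_1\oplus M_2$. The projection $\Gamma\to M_1$ is an isomorphism because its image under $\Phi$ is one. So $\Phi$ is full, and Theorem A(1) is proved.

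**Finitely generated modules.** A finitely generated $X\in\mathcal I_0$ has a finite filtration by highest weight modules. Each factor is a quotient of some $\Delta_\nu\langle e\rangle$, so it lies in the image of $\Phi$.

Inductively, suppose $0\to\Phi M'\to X\to\Phi M''\to0$ is exact, with $M''$ a quotient of a Weyl module. Choose $\Omega$ with $M',M''\in\mathcal K_\Omega$, and choose $P\twoheadrightarrow M''$. By (7), $X$ is a quotient of $\Phi(P\oplus M')$, so it lies in the image of $\Phi$. The bijection on submodules shows that $M$ is finitely generated exactly when $\Phi M$ is.

Now let $k<n$. By Lemma 3, all composition factors of $\Delta=\Delta_\nu^c\langle e\rangle$ have twist $c$. Let $L\subset\Delta'^\vee$ be simple of twist $c'\ne c$. Then $\operatorname{Hom}(\Delta,\Delta'^\vee/L)=0$, so (6) gives $\operatorname{Ext}^1(\Delta,L)=0$.

By filtration, $\operatorname{Ext}^1(\Delta,Y)=0$ whenever all composition factors of $Y$ have twist $c'$. The same holds for quotients of $\Delta$, because submodules of $\Delta$ have no nonzero maps to $Y$. Induction on a highest weight filtration now splits any finitely generated module according to twists. This proves Theorem A(3). ∎

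**Proof of Theorem B.** By Proposition 4 and Weyl's formula, $\operatorname{ch}\Phi(V(\nu))$ is the coefficient of $z_1^{\nu_1}\cdots z_k^{\nu_k}$ in
$$f(z_1)\cdots f(z_k)\prod_{a<b}\Big(1-\frac{z_b}{z_a}\Big)\prod_{r\ge1}\Big[(1-q^r)^{k-1}\prod_{a\ne b}\Big(1-q^r\frac{z_a}{z_b}\Big)\Big].$$
The denominator identity of $\widehat{\mathfrak{sl}}_k$ rewrites the factor following $f(z_1)\cdots f(z_k)$ as
$$\sum_\gamma q^{\frac k2\sum\gamma_b^2-\sum b\gamma_b}\det\big(z_a^{\,a-b+k\gamma_b}\big).$$
So the coefficient is $\chi_\nu$. The Euler characteristic of $C(M)$ is linear in $\operatorname{ch}M$, and the first formula follows.

If $k=n-m$, then $\ell=-k$ is critical. The second formula then follows from the formula of Arakawa and Frenkel–Gaitsgory [A, Theorem 1; FG]:
$$\operatorname{ch}S(\nu)=\frac{\varphi(q)^{k-1}\operatorname{ch}V(\nu)}{\prod_{a<b}(1-q^{\nu_a-\nu_b+b-a})}.\qquad∎$$

## 6. Proof of Theorem C

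### 6.1. Part 1

Let $A$ be a nonzero graded vertex algebra quotient of $V^\ell(\mathfrak s)=V(0)$. Then $C(A)$ is a differential vertex superalgebra, and it acts on $C(M)$ for every $A$-module $M\in\mathcal K$. So the action of $V^k(\mathfrak g)$ on $\Phi(M)$ factors through $\Phi(A)$. The map $V^k(\mathfrak g)\to\Phi(A)$ is onto, by Proposition 5.

For $A=V_\ell(\mathfrak s)$ we have $\Phi(A)=L_0=V_k(\mathfrak g)$. This proves the "if" direction.

Conversely, suppose $S(\nu)$ is not a $V_\ell(\mathfrak s)$-module. The class of $V_k(\mathfrak g)$-modules is stable under twists and under $\sigma^{\pm1}$, because these are given by Li's $\Delta$-operators [Li]. So it suffices to show that $L_{\nu+N}$ is not a $V_k(\mathfrak g)$-module for large $N$.

Let $A=V^\ell(\mathfrak s)/\operatorname{Ann}S(\nu)$. Its maximal graded ideal $\mathfrak m$ is nonzero. In the lowest degree of $\mathfrak m$, choose a simple $GL_k$-submodule $Y\cong W_\mu^*$. It is killed by $\mathfrak s_+$.

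For $a\in Y$, let $o(a)$ be its degree-preserving mode, acting on the top $W_\nu^*$ of $S(\nu)$. We have $[x(r),a(z)]=z^r(x\cdot a)(z)$, and both $S(\nu)$ and its dual are generated by their tops. If $o$ vanished on $Y$, all matrix coefficients of $a(z)$ would therefore vanish, contrary to the definition of $A$. Being equivariant, $o$ is injective on $Y$.

Let $\mathbf y=(y_{\bar ja}(-1))_{j,a\le k}$, and let $\alpha,\beta$ be the partitions attached to $\mu$. Let $p(\mathbf x,\mathbf y)$ be the product of the leading principal minors of $\mathbf x$ of sizes $\alpha'_1,\alpha'_2,\dots$ and the trailing principal minors of $\mathbf y$ of sizes $\beta'_1,\beta'_2,\dots$.

This polynomial generates a copy of $W_\mu$ in $F$. The elements of this copy involve disjoint sets of rows of $\mathbf x$ and $\mathbf y$, so $\mathfrak s_+$ kills them. Take a basis $p_i$ of it and the dual basis $a_i$ of $Y$. Then $u=\sum p_i\otimes a_i$ is invariant under $GL_k$ and $\mathfrak s_+$, so it is a cocycle in $C(\mathfrak m)$. Its class in $\Phi(A)$ comes from the maximal graded ideal of $V^k(\mathfrak g)$.

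The part of $C(S(\nu+N))$ with $d=0$ equals its own cohomology. On it, the degree-preserving mode of $u$ is
$$u_0=\sum_i p_i(\mathbf x,\partial/\partial\mathbf x)\otimes o(a_i),$$
with derivatives on the right. Let $h$ be the degree of $p$ in $\mathbf y$. For $f\in T_\nu$,
$$(\det\mathbf x)^{-N}u_0(\det\mathbf x)^Nf=N^h\sum_ip_i\big(\mathbf x,(\mathbf x^{-1})^{T}\big)\,o(a_i)f+\text{lower powers of }N.$$
At $\mathbf x=1$ the leading coefficient is $o(a)f(1)$, where $a=\sum p_i(1,1)a_i$. Since $p(1,1)=1$, we have $a\ne0$. The value $f(1)\in W_\nu^*$ is arbitrary. Hence $u_0\ne0$ on $L_{\nu+N}$ for large $N$. ∎

### 6.2. Part 2 for $k<n$

Let $\tilde V\in\mathcal I$ be the quotient of $V^k(\mathfrak g)$ by the submodule generated by $E_{1m}(-1)^{k+1}\mathbf1$. Condition (ii) says that $\tilde V$ is simple. For every $k$ it implies (i), because $E_{1m}(z)^{k+1}=0$ on integrable $\widehat{\mathfrak{sl}}_m$-modules of level $k$ [FZ].

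Let $k<n$. By Lemma 2 and Proposition 5, $\tilde V=\Delta_0=\Phi(V^\ell(\mathfrak s))$. By Theorem A, (ii) holds exactly when $V^\ell(\mathfrak s)$ is simple.

This is automatic for $k=1$. For $k\ge2$, Gorelik–Kac [GK1, Theorem 0.2.1] show that $V^\ell(\mathfrak{sl}_k)$ is non-simple exactly when $\ell+k\in\mathbb Q_{\ge0}\setminus\{1,\frac12,\frac13,\dots\}$. Since $\ell+k=n-m-k$, conditions (ii) and (iii) are equivalent.

Assume (i), with $k\ge2$. By part 1, every $S(\nu)$ is a $V_\ell(\mathfrak s)$-module. This excludes $\ell=-k$: there the Segal–Sugawara vector lies in the maximal graded ideal, but acts on the top of $S(1,0,\dots,0)$ by a nonzero Casimir eigenvalue.

The image of the maximal ideal in the Zhu algebra $U(\mathfrak s)$ kills all simple finite-dimensional modules, so it is zero. By [FZ], the maximal ideal then kills every simple highest weight module of level $\ell$. Since $\ell\ne-k$, these include generic Verma modules. By PBW, $V^\ell(\mathfrak s)$ acts faithfully on a Verma module. So $V^\ell(\mathfrak s)$ is simple, and (ii) holds. ∎

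### 6.3. Part 2 for $k\ge n$

Here (iii) holds, so we must show that $\tilde V$ is simple. Put $\kappa=k+m-n\ge m$, and write $L_0=V_k(\mathfrak g)$.

Let $X\in\mathcal I$ be simple. We pass from the highest weight of $\sigma^NX$ to that of $\sigma^{N+1}X$ by $mn$ odd reflections, one for each $\epsilon_i-\eta_j$ in a fixed order, followed by $\sigma$. Call a reflection *atypical* if it fixes the highest weight. Let $t_N(X)$ be the number of atypical reflections in this passage. We claim that
$$\sum_{N\in\mathbb Z}t_N(X)\le mn.\tag{8}$$

Put $A_i=(\lambda+\rho,\epsilon_i)$ and $B_j=(\lambda+\rho,\eta_j)$, for the current highest weight $\lambda$ and Weyl vector $\rho$. The reflection $(i,j)$ is atypical exactly when $A_i=B_j$. In that case it adds 1 to both numbers, and otherwise it changes nothing. The step $\sigma$ adds $k-n$ to each $A_i$ and $-m$ to each $B_j$. So between successive visits to $(i,j)$, the number $A_i-B_j$ increases by at least $\kappa-(m-1)>0$. Each pair is therefore atypical at most once, which proves (8).

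Let $e_N(X)$ be the lowest energy of $\sigma^NX$, and $s_N(X)$ the value of its standard highest weight on $\omega$. Then
$$s_{N+1}=s_N+m(k-n)+t_N,\qquad e_{N+1}=e_N+s_{N+1}-\tfrac{km}2.$$
For $L_0$ we have $t_0=mn$, so all other $t_N$ vanish. It follows that
$$e_N(L_0)=\tfrac12kmN^2-\tfrac12mn|N|(|N|-1).$$
This is also the lowest energy of $\sigma^NV^k(\mathfrak g)$. Indeed, there the vacuum has energy $kmN^2/2$, and a PBW factor $x(-r)$ with $[\omega,x]=tx$ has energy $r+Nt$. The factors with $t\ne0$ are odd.

Now let $X$ be a composition factor of $\tilde V$. Put $\bar e_N=e_N(X)-e_N(L_0)\ge0$ and $\bar s_N=s_N(X)-s_N(L_0)=\bar e_N-\bar e_{N-1}$. By (8), $\bar s_N$ takes constant values $\bar s_\pm$ as $N\to\pm\infty$, and $\bar s_+\le\bar s_-$. On the other hand, $\bar e_N\ge0$ forces $\bar s_+\ge0\ge\bar s_-$. Hence $\bar s_\pm=0$.

Fix $N=-M\ll0$ with $\bar s_N=0$ and $t_N(X)=0$, and write $\bar e=\bar e_N$. The highest weight of $\sigma^NL_0$ is $\lambda^0=M\big((n-k)\sum\epsilon_i-m\sum\eta_j\big)$. Write that of $\sigma^NX$ as $\lambda^0+\sum a_i\epsilon_i+\sum b_j\eta_j$. Both sequences are weakly decreasing. Also $\sum a_i=\bar s_N=0$, and $\sum b_j=0$ because $I(0)$ acts by a scalar.

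The monomial $\prod_{r\le M}\prod_{i,j}E_{i\bar j}(-r)\mathbf1$ has weight $\lambda^0$ and the lowest energy. Removing one of its factors neither lowers the energy nor raises an $\epsilon$-coordinate. Adding any other PBW factor costs energy at least 1 and raises at most one $\epsilon$-coordinate, by 1. Hence
$$\sum_i(a_i)_+\le\bar e.$$

Condition (1) for $\sigma^NX$ would give $A_m=B_{s+1}$, which is incompatible with $t_N(X)=0$. So the classification gives $k'\ge n$, that is, $a_1-a_m\le k-n$.

The Sugawara operator acts on a highest weight vector of weight $\lambda$ by $\big((\lambda,\lambda+2\rho)+\lambda(I)^2/k\big)/2\kappa$. Its difference from $D$ is an endomorphism of $\sigma^NV^k(\mathfrak g)$, hence a scalar. Therefore
$$2\kappa\bar e=\sum_ia_i(a_i+m+1-2i)-\sum_jb_j(b_j+n+1-2j).$$
The second sum is nonnegative and vanishes only if all $b_j=0$. Since $\sum a_i=0$, the first sum is at most
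$$(a_1-a_m+2m-2)\sum_i(a_i)_+\le(\kappa+m-2)\,\bar e.$$
As $\kappa+m-2<2\kappa$, we get $\bar e=0$, and then all $a_i$ and $b_j$ vanish. So $X\cong L_0$, with the same energies. This factor occurs only once in $\tilde V$, whose energy 0 space is one-dimensional. Hence $\tilde V$ is simple. ∎
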